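\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\fa}{\mathfrak{a}}
\newtheorem{theoremin}{Theorem}
\newtheorem{corollaryin}{Corollary}
\newtheorem{remarkin}{Remark}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{claim}{Claim}

\title{On the conditions to extend Laplacian flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

This paper shows that a bound on the torsion, or equivalently on the scalar curvature, does not suffice to extend a complete Laplacian flow of closed $G_2$-structures. It also finds the slowest rate at which the curvature can blow up under such a bound.

Let $\varphi$ be a closed $G_2$-structure on $M^7$, with metric $g$. Its torsion is the $2$-form $\tau$ determined by $d{*\varphi}=\tau\wedge\varphi$. By~\cite{Br}, $\Delta_\varphi\varphi=d\tau$ and $R=-\frac12|\tau|^2$. The Laplacian flow is $\partial_t\varphi=d\tau$. We call a solution on $[0,T)$ \emph{regular} if every $g(t)$ is complete, and $Rm$, $\tau$ and all their covariant derivatives are bounded on $M\times[0,t_1]$ for each $t_1<T$. Set
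\begin{align*}
 O(t)=\sup_M|\tau|,\qquad \Lambda(t)=\sup_M\left(|Rm|^2+|\nabla\tau|^2\right)^{\frac12},\qquad Q(t)=\sup_{[0,t]}\Lambda .
\end{align*}

Lotay and Wei~\cite{LW} proved that on a closed manifold the flow extends as long as its velocity $d\tau$ is bounded. They asked whether a bound on $\tau$ is enough. Fine and Yao~\cite{FY} proved that it is enough for flows coming from hypersymplectic $4$-manifolds; see~\cite{LL} for a recent account of the problem. For complete flows we answer the question in the negative.

\begin{theoremin}[Singularities with bounded torsion]
Let $M$ be $\Lambda^2_-S^4$ or $\Lambda^2_-\mathbb{CP}^2$. For every integer $N\geq3$ and every $\eta>0$, there is a regular Laplacian flow $\{(M,\varphi(t)),\,0\le t<1\}$, with asymptotically conical time slices, which has the following properties.
\begin{itemize}
\item $|\tau|\le\eta$ on $M\times[0,1)$.
\item For some constant $C$,
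\begin{align}
 C^{-1}(1-t)^{-\frac{2N}{3}}\le\sup_M|Rm|_{g(t)}\le\Lambda(t)\le C(1-t)^{-\frac{2N}{3}}. \label{eq:rate}
\end{align}
\item Rescale $\varphi(t)$ so that the zero section has fixed size. As $t\to1$, the result converges, smoothly on compact sets and up to diffeomorphisms, to the torsion-free structure of Bryant and Salamon~\cite{BS}.
\end{itemize}
\label{thm:main}
\end{theoremin}

The next estimate holds for all regular flows, including those on closed manifolds. It needs no symmetry and no non-collapsing condition.

\begin{theoremin}[Curvature ratio estimate]
There is an absolute constant $C$ such that every regular Laplacian flow satisfies
\begin{align}
 -\frac{d}{dt}Q(t)^{-\frac12}\le C\sup_{[t-Q(t)^{-1},\,t]}O \label{eq:ratio}
\end{align}
for almost every $t$ with $tQ(t)\ge1$. In particular, if $|\tau|\le S$ and $Q(t)\to\infty$ as $t\to T<\infty$, then $Q(t)\ge (CS)^{-2}(T-t)^{-2}$ for $t$ close to $T$.
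\label{thm:ratio}
\end{theoremin}

\begin{corollaryin}[Blow-up exponents]
Regular Laplacian flows with bounded scalar curvature can become singular in finite time. If such a flow has $Q(t)\asymp(T-t)^{-p}$ with $p>0$, then $p\ge2$. The value $p=2$ occurs, and so do arbitrarily large values.
\label{cor:exp}
\end{corollaryin}

The idea of Theorem~\ref{thm:ratio} is taken from Chen and Wang's work on the Ricci flow~\cite{CW}. At the scale of its largest curvature a flow is uniformly smooth, after a local lift. The curvature can therefore change only when the structure moves by a definite amount, and this motion is controlled by a lower-order quantity which solves a linear equation. Theorem~\ref{thm:ratio} is the direct analogue of their estimates. For Theorem~\ref{thm:main} we study symmetric flows and obtain Proposition~\ref{prop:neck}, in which the curvature scale is read off from a primitive of $\varphi$. Comparing that primitive with the heat kernel of $\R^3$, we steer the curvature scale to zero. No spectral analysis on the Bryant--Salamon manifold is needed.

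\begin{remarkin}
The question in~\cite{LW} is posed for closed manifolds. Our examples are not compact, and we do not decide the closed case. They do show that no local argument, and no argument valid for all regular flows, can give a positive answer.
\end{remarkin}

\begin{remarkin}
The finite-time singularities previously known to us are self-similar ones, such as those in~\cite{La,Fo,HN}, whose torsion grows like $(T-t)^{-1/2}$. To our knowledge, Theorem~\ref{thm:main} gives the first Type II singularities of the Laplacian flow. On closed manifolds, a $\limsup$ form of the last assertion of Theorem~\ref{thm:ratio} is due to G.~Chen~\cite{Ch}, who used a non-collapsing theorem.

Singularities with bounded mean curvature were found by Stolarski~\cite{St}, and in the Lagrangian case by Stolarski and Su~\cite{SS}. For the Ricci flow with bounded scalar curvature, see~\cite{OA}. The topological selection of initial data that we use follows Vel\'azquez~\cite{Ve}.
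\end{remarkin}

Section 2 proves Theorem~\ref{thm:ratio} and Proposition~\ref{prop:neck}. Section 3 estimates the torsion and proves Theorem~\ref{thm:main} and Corollary~\ref{cor:exp}.

\section{Curvature estimates}

We use two results of~\cite{LW}; see also~\cite{Ch} for the local form of the second. First, the torsion satisfies
\begin{align}
 \partial_t\tau=\Delta\tau+Rm*\tau+\nabla\tau*\tau+\tau*\tau*\tau, \label{eq:tau}
\end{align}
where $*$ denotes contractions with $g$, $\varphi$ and $*\varphi$. Second, if $\Lambda\le1$ on $[t-1,t]$, then $|\nabla^kRm|+|\nabla^{k+1}\tau|\le C_k$ on $M\times[t-\frac12,t]$ for every $k$.

\begin{proof}[Proof of Theorem~\ref{thm:ratio}]
Fix $t$ with $tQ(t)\ge1$, and let $S$ be the supremum in (\ref{eq:ratio}). Rescale so that $Q(t)=1$. The torsion bound on $[t-1,t]$ becomes $S'=SQ(t)^{-1/2}$. It is at most an absolute constant, because $|\tau|^2=-2R$.

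As in~\cite{CW}, pull the flow back by the exponential map of $g(t)$ at any point, on a ball of fixed radius below the conjugate radius. In these coordinates, (\ref{eq:tau}) is a uniformly parabolic linear system for $\tau$ on the time interval $[t-\frac12,t]$. Its coefficients are bounded in every $C^k$. Interior estimates give $|\nabla^k\tau|\le C_kS'$ at time $t$.

Since $\partial_tg$ is a pointwise linear function of $d\tau$, it follows that $|\partial_tRm|+|\partial_t\nabla\tau|\le CS'$. Scaling back gives $Q'\le CSQ^{3/2}$ almost everywhere, which is (\ref{eq:ratio}). Integration from $t$ to $T$ gives the last assertion.
\end{proof}

We now turn to symmetric flows. Let $\Sigma$ be $S^4$ or $\mathbb{CP}^2$, let $M=\Lambda^2_-\Sigma$, and let $Z$ be the unit sphere bundle. We recall the invariant forms on $Z$ from~\cite{BS,CS,HN}. In a suitable local coframe, with $e^1,e^2$ vertical, they are
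\begin{gather*}
 \omega_1=e^{12},\qquad\omega_2=e^{34}+e^{56},\qquad \alpha+i\beta=(e^1+ie^2)\wedge(e^3+ie^4)\wedge(e^5+ie^6),\\
 d\omega_1=\tfrac12\alpha,\qquad d\omega_2=\alpha,\qquad d\beta=-2\omega_1\wedge\omega_2-\omega_2^2 .
\end{gather*}
Let $g_1$ be the unit round metric on the fibres, and let $g_2=\sum_{i\geq 3}(e^i)^2$, which is pulled back from $\Sigma$. Positive functions $x(s),y(s)$ define the $G_2$-structure
\begin{align*}
 \varphi=ds\wedge\omega+v\alpha,\qquad *\varphi=\tfrac12\omega^2-v\,ds\wedge\beta,\qquad g=ds^2+x^2g_1+y^2g_2,
\end{align*}
where $\omega=x^2\omega_1+y^2\omega_2$ and $v=xy^2$. It is closed exactly when $v_s=w$, where $w=\frac12x^2+y^2$.

We take $v$ as the radial coordinate in the fibres of $M$, and as the unknown we take
\begin{align*}
 P=y^4-x^2y^2 .
\end{align*}
On $\mathcal D=\{(P,v):v>0,\text{ or }v=0\text{ and }P>0\}$, the quantity $Y=y^2$ is the largest root of $Y^3-PY=v^2$. It is positive and is a smooth function of $(P,v^2)$. Then $x=v/Y$ and $w=Y+v^2/(2Y^2)$. Put
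\begin{align*}
 a=\frac{x^2}{w}=\frac{2v^2}{v^2+2Y^3},\qquad b=\frac{y^2}{w}=1-\frac a2,\qquad B(v)=\int_0^v\left(a-\tfrac23\right)dv .
\end{align*}

Every smooth even function $P(v)$ with $P(0)>0$ gives a closed $G_2$-structure
\begin{align}
 \varphi_P=dv\wedge(a\omega_1+b\omega_2)+v\alpha=d\left(\tfrac23v(\omega_1+\omega_2)+B(\omega_1-\tfrac12\omega_2)\right). \label{eq:phi}
\end{align}
It is smooth across the zero section. Indeed,
$\varphi_P=d(v\omega_2)+av^{-2}\left(v^2dv\wedge\omega_1-\frac12v\,dv\wedge v\omega_2\right)$.
Here $v\omega_2$ is a multiple of the tautological $2$-form, $v^2dv\wedge\omega_1$ is the vertical volume form, and $av^{-2}$ is smooth. The metric $w^{-2}dv^2+v^2Y^{-2}g_1+Yg_2$ is also smooth and nondegenerate there, since $w=Y$ at $v=0$.

We record some algebra. From $v^2=w^3ab^2$ and $P=w^2b(b-a)$ we get
\begin{align*}
 z:=Pv^{-\frac43}=a^{-\frac23}b^{-\frac13}(b-a),\qquad \frac{dz}{da}=-\frac23a^{-\frac53}b^{-\frac43},\qquad w^2=v^{\frac43}(ab^2)^{-\frac23}.
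\end{align*}
Hence $a=\fa(z)$ for a smooth decreasing bijection $\fa:\R\to(0,2)$, and $w^2=v^{4/3}\Gamma(z)$ for a smooth function $\Gamma$. They satisfy
\begin{gather}
 \fa(0)=\tfrac23,\qquad \fa'(0)=-\tfrac49,\qquad |\fa'|+|\fa''|+|z\fa'|\le C, \label{eq:afacts}\\
 \Gamma(0)=\tfrac94,\qquad \Gamma'=1-a/b,\qquad |\Gamma'|\le C\ \text{ on }[-1,\infty). \label{eq:Gfacts}
\end{gather}
Differentiating $a=\fa(Pv^{-4/3})$ gives
\begin{align}
 a_t=-\frac{3a}{2w^2}P_t,\qquad \frac{w^2a_v}{a}=\frac{2P}{v}-\frac32P_v. \label{eq:da}
\end{align}

\begin{lemma}
The torsion of $\varphi_P$ satisfies $|\tau|=\sqrt{3/2}\,|P_v|/Y$. Suppose $P(v,t)$ solves
\begin{align}
 P_t=w^2P_{vv}+\frac{2P}{v}P_v-\frac32P_v^2. \label{eq:P}
\end{align}
Then
\begin{align}
 B_t=-\frac32aP_v=w^2\left(B_{vv}+\frac{3ab}{v}B_v\right), \label{eq:B}
\end{align}
and $\partial_t\varphi_P=d\tau-\mathcal L_V\varphi_P$ for the smooth vector field $V=\frac{b-a}{2b}P_v\,\partial_v$.
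\label{lem:reduce}
\end{lemma}

\begin{proof}
Try $\tau=u\,(x^2\omega_1-\frac12y^2\omega_2)$. The equation $d{*\varphi}=\tau\wedge\varphi$ becomes
\begin{align*}
 (y^4)_s-2v=-uy^4,\qquad (x^2y^2)_s-2v=\tfrac12ux^2y^2 .
\end{align*}
Divide the first equation by $y^4$, divide the second by $\frac12x^2y^2$, and add. The result is $v_s=w$, which holds. The difference of the two equations is $P_s=-uy^2w$. So both hold with $u=-P_v/Y$, and this gives $|\tau|$.

By (\ref{eq:da}), equation (\ref{eq:P}) is equivalent to $a_t=-\frac32(aP_v)_v$. Integrating from $v=0$ gives the first equality in (\ref{eq:B}). The second follows from (\ref{eq:da}) and $P=-\frac32w^2bB_v$.

Finally, $\tau-\iota_V\varphi_P=-\frac32aP_v(\omega_1-\frac12\omega_2)$. Apply $d$ and compare with (\ref{eq:phi}). The field $V$ is smooth because $P_v$ is odd in $v$.
\end{proof}

Pulling back by the flow of $V$ turns $\varphi_P$ into a Laplacian flow. The constant solutions $P>0$ are the Bryant--Salamon structures. The solution $P=0$ is their asymptotic cone, whose radius is $r=2v^{1/3}$. From now on we use $r$ and $v$ interchangeably, and we write
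\begin{align*}
 q=P_v,\qquad \eps(t)=P(0,t)^{\frac14}.
\end{align*}
The zero section carries the metric $\eps^2g_2$.

\begin{lemma}
Let $P_0$ be smooth and even in $v$, with $P_0(0)>0$. Suppose that for large $r$ it is a constant plus a Schwartz function of $r$. Then (\ref{eq:P}) has a unique maximal smooth even solution such that $P(0,t)>0$ and, on compact time intervals, $P$ and all its $r$-derivatives are bounded for $r\geq1$.

This solution satisfies $|P|\le\sup|P_0|$ and depends continuously on smooth parameters in $P_0$. It extends past $t_1$ if $\eps^{-1}$ and $\sup|q|$ are bounded on $[0,t_1)$.
\label{lem:exist}
\end{lemma}

\begin{proof}
Regard $P$ as a radial function of $\xi\in\R^3$, with $|\xi|=v$. Equation (\ref{eq:P}) becomes
\begin{align}
 P_t=w^2\Delta_\xi P-\left(\frac4Y+\frac{v^2}{2Y^4}\right)\xi\cdot\nabla_\xi P-\frac32|\nabla_\xi P|^2. \label{eq:Pxi}
\end{align}
The coefficients are smooth functions of $(P,\xi)$ as long as $(P,v)\in\mathcal D$. For bounded $P$ we have $Y\sim v^{2/3}$ and $w^2\sim\frac94v^{4/3}$ as $v\to\infty$. So (\ref{eq:Pxi}) is uniformly parabolic, with bounded coefficients, for the metric $(1+|\xi|^2)^{-2/3}|d\xi|^2$. This metric is complete and has bounded geometry. Local existence, uniqueness and continuous dependence in H\"older spaces are standard, and the maximum principle bounds $P$.

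The equation can be written in divergence form with quadratic growth in the gradient. Hence, while $P$ stays in a range where the equation is uniformly parabolic, a bound on $P$ gives interior bounds on all derivatives~\cite[Chapter V]{LSU}. Bounds on $\eps^{-1}$ and $q$ keep $P$ bounded below by a positive constant near $v=0$, so they keep it in such a range.
\end{proof}

In particular $q=O(r^{-2})$ at infinity, uniformly on compact time intervals. Equation (\ref{eq:P}) and the functions above are compatible with the scaling $(P,v,Y,t)\mapsto(\ell^4P,\ell^3v,\ell^2Y,\ell^2t)$.

Let $w_0=\frac32v^{2/3}$ be the value of $w$ on the cone. From now on $\Delta$ denotes the operator
\begin{align*}
 \Delta f=(w_0^2f_v)_v=f_{rr}+\tfrac2rf_r .
\end{align*}
It is the Laplacian of a second copy of $\R^3$, whose radius is $r$, and we view $B$ as a bounded $C^2$ radial function on this copy. The next proposition says that $B$ determines the curvature scale $\eps$, and that $B$ almost solves the heat equation.

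\begin{proposition}
There are absolute constants $\kappa>0$ and $C$ with the following property. If $P$ solves (\ref{eq:P}) and $|q(\cdot,t)|\le L$ on $[0,r]$, then at $(r,t)$ we have
\begin{align}
 |B+\kappa\eps^3|&\le C\left(\eps^4r^{-1}+Lr^2\right), \label{eq:neck}\\
 |B_t-\Delta B|&\le C\left(\eps^{\frac72}r^{-\frac52}+L^2r^{-1}\right). \label{eq:heat}
\end{align}
\label{prop:neck}
\end{proposition}

\begin{proof}
Let $\kappa=\int_0^\infty\left(\frac23-\fa(v^{-4/3})\right)dv$. It is positive and finite by (\ref{eq:afacts}), and
\begin{align}
 \int_0^v\left(\fa(\eps^4v^{-\frac43})-\tfrac23\right)dv=-\kappa\eps^3+O\left(\eps^3\min\{1,\eps/r\}\right). \label{eq:BS}
\end{align}
Since $|P-\eps^4|\le Lv$, we have $|a-\fa(\eps^4v^{-4/3})|\le CLv^{-1/3}$ on $[0,r]$. Integration gives (\ref{eq:neck}).

Put $\gamma(z)=z+\frac94(\fa(z)-\frac23)$, so that $P+w_0^2B_v=v^{4/3}\gamma(z)$. By (\ref{eq:B}),
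\begin{align*}
 B_t-\Delta B=-\tfrac32B_vq-\left(v^{\frac43}\gamma(z)\right)_v=-\left(\tfrac32B_v+\gamma'\right)q-\tfrac43v^{\frac13}(\gamma-z\gamma').
\end{align*}
Let $\zeta=\min\{1,|z|\}$. By (\ref{eq:afacts}), $|B_v|+|\gamma'|\le C\zeta$ and $|\gamma-z\gamma'|\le C\zeta^2$. Thus
\begin{align*}
 |B_t-\Delta B|\le C(|q|\zeta+r\zeta^2)\le C(L^2r^{-1}+r\zeta^2).
\end{align*}
Now use $\zeta\le C\left(\min\{1,\eps^4r^{-4}\}+L/r\right)$ and $r\min\{1,\eps^8r^{-8}\}\le\eps^{7/2}r^{-5/2}$.
\end{proof}

The first bound in the last display also shows that $B_t-\Delta B$ is bounded on compact time intervals. So Duhamel's formula applies to $B$.

\section{Torsion estimates}

Proposition~\ref{prop:neck} suggests how to proceed. We make $B$ follow a solution of the heat equation which vanishes to order $N$ in time at $(r,t)=(0,1)$. Then $\eps^3\approx(1-t)^N$ and $q\approx -B_t\approx(1-t)^{N-1}$ near the zero section. The torsion $q/\eps^2$ has size $(1-t)^{N/3-1}$, which is bounded when $N\ge3$.

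Fix $N\ge3$. In this section $C$ depends only on $N$ unless we say otherwise. Put
\begin{align*}
 \sigma=1-t,\qquad \rho=\sqrt{\sigma+r^2},\qquad G_t=(4\pi t)^{-\frac32}e^{-r^2/4t}.
\end{align*}
Let $E_j$ be the radial polynomial solution of the heat equation on $\R^3$ with $E_j(0,t)=(t-1)^j/j!$. Then $|E_j|\le C\rho^{2j}$. A smooth radial solution $H$ has the Taylor series $\sum_j\partial_t^jH(0,1)E_j$ at $(0,1)$. We need the following pointwise expansion, which is of the type studied in~\cite{Han}.

\begin{lemma}
Let $f$ and $F$ be radial, with $|f|\le1+r^{-1/2}$ on $\R^3$ and $|F|\le\rho^{2N+1}r^{-5/2}$ on $\R^3\times[0,1)$. Define
\begin{align*}
 W(t)=G_t*f+\int_0^tG_{t-t'}*F(t')\,dt',\qquad c_j=\int f\,\Delta^jG_1+\int_0^1\!\!\int F\,\Delta^jG_{1-t'} .
\end{align*}
Then $\left|W-\sum_{j<N}c_jE_j\right|\le C\left(\rho^{2N}+\rho^{2N+1}r^{-1/2}\right)$ on $\R^3\times[0,1)$.
\label{lem:taylor}
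\end{lemma}

\begin{proof}
Since $r^{-1/2}$ is superharmonic, $|G_t*f|\le1+r^{-1/2}$. Also $G_t*f$ has bounded derivatives where $\rho\le\frac12$. This proves the lemma when $F=0$, so we may assume $f=0$.

For $j\le N$ we have
\begin{align}
 \int|F|\,|\Delta^jG_\sigma|\le C\sigma^{N-j-\frac34}, \label{eq:moment}
\end{align}
and hence $|c_j|\le C$. It therefore suffices to bound $W-\sum_{j\le N}c_jE_j$ by $C\rho^{2N+1}r^{-1/2}$.

Fix a point, and denote by $\rho'$ the value of $\rho$ at the source point. The space-time integral of $|F|$ over a shell $\{k\le\rho'\le2k\}$ is at most $Ck^{2N+7/2}$. Split $F$ into its parts on $\{\rho'\le8\rho\}$ and on $\{\rho'>8\rho\}$.

The first part contributes at most $C\rho^{2N+1}r^{-1/2}$ to $W$, because the Newtonian potential of $r^{-5/2}$ is $4r^{-1/2}$. To $c_jE_j$ it contributes at most
$C\sum k^{2N+7/2}k^{-3-2j}\rho^{2j}\le C\rho^{2N+1/2}$, where the sum is over dyadic $k\le8\rho$.

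For the second part, extend the heat kernel by zero for $t\le t'$. It is smooth on the parabolic box of size $\rho$ at $(0,1)$, and its derivatives of parabolic order $i$ are at most $C\rho'^{-3-i}$ there. Subtract its Taylor polynomial of parabolic degree $2N+1$. After integration against the radial function $F$, this polynomial gives exactly the contribution to $\sum_{j\le N}c_jE_j$. The remainder is at most
$C\sum k^{2N+7/2}\rho^{2N+2}k^{-2N-5}\le C\rho^{2N+1/2}$, where the sum is over dyadic $k\ge8\rho$. Since $r\le\rho$, the lemma follows.
\end{proof}

We now choose the initial data. Consider the span of the functions $\partial_t^iG_{1+t}$, $0\le i\le N$. At $r=0$ its elements are all the polynomials in $t$ of degree at most $N$, multiplied by $(1+t)^{-N-3/2}$. So it contains solutions $H_0,\dots,H_N$ of the heat equation with
\begin{align*}
 h(t):=H_N(0,t)=(1-t)^N(1+t)^{-N-\frac32},\qquad \partial_t^jH_i(0,1)=\delta_{ij}\quad(0\le i,j<N).
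\end{align*}
In particular, $h\asymp\sigma^N$, $|H_N|\le C\rho^{2N}$, and $|H_N-h|\le Cr^2\rho^{2N-2}$.

Fix a smooth function $\chi$ equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. For small $\delta>0$ and $\lambda\in\R^N$ with $|\lambda|\le2$, define $H$, $\eps_0$ and $P_0$ by
\begin{gather*}
 H=H_N-\delta^{\frac1{12}}\sum_{i<N}\lambda_iH_i,\qquad \kappa\eps_0^3=\delta H(0,0),\\
 P_0=\eps_0^4+\delta\,\chi(r/\eps_0)\,w_0^2\,H_v(\cdot,0).
\end{gather*}
Let $P$ be the solution given by Lemma~\ref{lem:exist}. We have $\eps_0\asymp\delta^{1/3}$, and we claim that
\begin{align}
 |q(\cdot,0)|\le C\delta,\qquad |B(\cdot,0)+\delta H(\cdot,0)|\le C\delta^{\frac76}\left(1+r^{-\frac12}\right). \label{eq:init}
\end{align}

The first bound follows from $q=\delta\chi\Delta H+\delta\eps_0^{-1}\chi'H_r$ and $H_r=O(r)$. For the second, write $z=z_1+z_2$ with $z_1=\eps_0^4v^{-4/3}$ and $z_2=\frac94\delta\chi H_v$. Then $|z_2|\le C\delta/r$, and $z_2/\delta$ decays rapidly at infinity. By (\ref{eq:afacts}),
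\begin{align*}
 a=\fa(z_1)-\delta\chi H_v+O\left(|z_2|\min\{1,z_1\}+z_2^2\right).
\end{align*}
The last term has $dv$-integral $O(\delta\eps_0^2+\delta^2)$. Replacing $\chi$ by $1$ changes the integral by $O(\delta\eps_0^2)$. Now (\ref{eq:BS}) and the choice of $\eps_0$ give (\ref{eq:init}).

The modes that have to be kept small are
\begin{align*}
 m_j(t)=\int_{\R^3}B(\cdot,t)\,\Delta^jG_\sigma,\qquad \mu_j(t)=\delta^{-\frac{13}{12}}\sigma^{j-N}m_j(t),\qquad 0\le j<N .
\end{align*}
Write $\mu=(\mu_0,\dots,\mu_{N-1})$. By (\ref{eq:init}),
\begin{align}
 \mu(0)=\lambda+O(\delta^{\frac1{12}}). \label{eq:mu0}
\end{align}
Given a constant $K$, call a time $t_1\in[0,1)$ \emph{admissible} if the solution exists on $[0,t_1]$ and satisfies there
\begin{align}
 \tfrac12\delta h\le\kappa\eps^3\le2\delta h,\qquad |q|\le L:=K\delta\min\{\rho,1\}^{2N-2}. \label{eq:boot}
\end{align}

We always take $\delta$ small and $K\delta^{1/12}\le1$. Note that $L$ is nondecreasing in $r$. Since $N\ge3$, (\ref{eq:boot}) gives $L\le\delta^{1/2}(\eps+r)$. Hence
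\begin{align}
 |P-\eps^4|\le Lv\le\delta^{\frac12}(\eps+r)r^3,\qquad z\ge-C\delta^{\frac12}\ge-1. \label{eq:Pclose}
\end{align}
Let $F=B_t-\Delta B$. We have $\eps^{7/2}\le C\delta^{7/6}\sigma^{N+1/2}$, again because $N\geq3$. We also have $L^2r^{3/2}\le\delta^{7/6}\rho^{2N+1}$. So (\ref{eq:heat}) gives
\begin{align}
 |F|\le C\delta^{\frac76}\rho^{2N+1}r^{-\frac52}. \label{eq:F}
\end{align}
Since $m_j'=\int F\Delta^jG_\sigma$, it follows from (\ref{eq:moment}) that at admissible times
\begin{align}
 \mu_j'=\frac{N-j}{\sigma}\mu_j+O\left(\delta^{\frac1{12}}\sigma^{-\frac34}\right). \label{eq:mu}
\end{align}

\begin{proposition}
There are constants $K$ and $\delta_0$, depending only on $N$, with the following property. Let $\delta\le\delta_0$, let $t_1$ be admissible, and suppose $|\mu(t_1)|\le3$. Then on $[0,t_1]$ we have
\begin{align*}
 \tfrac23\delta h\le\kappa\eps^3\le\tfrac32\delta h,\qquad |q|\le\tfrac12L .
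\end{align*}
\label{prop:improve}
\end{proposition}

\begin{proof}
All constants in the proof are independent of $K$.

\begin{claim}
On $[0,t_1]$ we have $|\kappa\eps^3-\delta h|\le C\delta^{13/12}\sigma^N$ and
\begin{align}
 |B+\delta H_N|\le C\delta\rho^{2N}\left(\delta^{\frac1{12}}+\delta^{\frac16}\rho\,r^{-\frac12}\right). \label{eq:Bclose}
\end{align}
\label{cl:1}
\end{claim}

Extend $F$ by zero after $t_1$, and put $f=(B+\delta H)(\cdot,0)$. Define $W$ and $c_j$ as in Lemma~\ref{lem:taylor}. On $[0,t_1]$, Duhamel's formula gives
\begin{align*}
 B+\delta H_N=\delta^{\frac{13}{12}}\sum_{i<N}\lambda_iH_i+W,\qquad m_j(t_1)=\delta^{\frac{13}{12}}\lambda_j+c_j .
\end{align*}
We have $|H_i-E_i|\le C\rho^{2N}$ for $i<N$. By (\ref{eq:init}), (\ref{eq:F}) and Lemma~\ref{lem:taylor}, the difference
\begin{align*}
 B+\delta H_N-\sum_{j<N}m_j(t_1)E_j
\end{align*}
is bounded by the right side of (\ref{eq:Bclose}). For $t\le t_1$ we have $1-t_1\le\rho^2$. So $|\mu(t_1)|\le3$ gives $|m_j(t_1)E_j|\le C\delta^{13/12}\rho^{2N}$, and (\ref{eq:Bclose}) follows.

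Now evaluate (\ref{eq:neck}) and (\ref{eq:Bclose}) at $r=\delta^{1/12}\sqrt\sigma$. The right side of (\ref{eq:Bclose}), and each of $\eps^4/r$, $Lr^2$ and $\delta|H_N-h|$, is at most $C\delta^{13/12}\sigma^N$. This proves Claim~\ref{cl:1}.

\begin{claim}
Fix $\theta\in(0,1)$, and let $\delta$ be small depending on $\theta$. Where $r\ge\theta\sqrt\sigma$, we have $|q|\le C_\theta\,\delta\min\{r,1\}^{2N-2}$.
\label{cl:2}
\end{claim}

First consider a point $(r_0,t_0)$ with $\theta\sqrt{1-t_0}\le r_0\le1$, and the cylinder
\begin{align*}
 [\tfrac12r_0,2r_0]\times[\max\{0,t_0-r_0^2\},t_0].
\end{align*}
On it $\rho\le C_\theta r_0$ and $\eps\le C_\theta\delta^{1/3}r_0$. Thus $|B|\le C_\theta\delta r_0^{2N}$ by (\ref{eq:Bclose}), and $|z|\le C_\theta\delta^{1/2}$ by (\ref{eq:Pclose}).

Rescale the cylinder to unit size. The interior estimates for (\ref{eq:P}) bound all derivatives of the rescaled $P$ on a smaller cylinder. So the second expression in (\ref{eq:B}) is a uniformly parabolic linear operator with bounded smooth coefficients, acting on $B$. The Schauder estimates give $|B_t|\le C_\theta\delta r_0^{2N-2}$ at $(r_0,t_0)$.

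If the cylinder meets $t=0$, then $r_0^2\ge\theta^2/2$. In that case $P_0$ and $B(\cdot,0)$ are $O(\delta)$ in every $C^k$ norm on $[\frac12r_0,2r_0]$, and the same estimates hold up to $t=0$. Since $B_t=-\frac32aq$ and $a\ge\frac12$, the claim holds for $r\le1$.

Differentiating (\ref{eq:P}) gives $\mathcal Lq=0$, where
\begin{align*}
 \mathcal L\Psi=\Psi_t-w^2\Psi_{vv}-\left((w^2)_v+\frac{2P}v-3q\right)\Psi_v+\frac{2(P-vq)}{v^2}\Psi .
\end{align*}
For $r\ge1$, this operator has bounded coefficients in the variable $r$. Its zeroth-order coefficient is at most $C(\eps^4+K\delta)\le1$ in absolute value. The maximum principle, with (\ref{eq:init}) and the bound at $r=1$, finishes the proof of Claim~\ref{cl:2}.

\begin{claim}
There is $\theta=\theta(N)$ such that $|q|\le C\delta\sigma^{N-1}$ where $r\le\theta\sqrt\sigma$.
\label{cl:3}
\end{claim}

Take $N\theta^2\le\frac12$, and let $\Psi=\sigma^{N-1}-N\sigma^{N-2}r^2$. In the region considered,
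\begin{align*}
 \tfrac12\sigma^{N-1}\le\Psi\le\sigma^{N-1},\qquad \Psi_t-\Delta\Psi\ge5N\sigma^{N-2},\qquad v|\Psi_v|+v^2|\Psi_{vv}|\le C\theta^2\Psi .
\end{align*}
By (\ref{eq:Gfacts}) and (\ref{eq:Pclose}),
\begin{align*}
 |w^2-w_0^2|\le C|P|,\qquad |(w^2-w_0^2)_v|\le C\left(|P|/v+|q|\right).
\end{align*}
We also have $|P|\le\eps^4+Lv$ and $P-vq\ge\eps^4-2Lv$. Therefore
\begin{align*}
 \mathcal L\Psi\ge5N\sigma^{N-2}-C\theta^2\left(\frac{\eps^4}{v^2}+\frac Lv\right)\Psi+\left(\frac{2\eps^4}{v^2}-\frac{4L}v\right)\Psi .
\end{align*}
Fix $\theta$ so that $C\theta^2\le1$. In this region $L^2\eps^{-4}\le CK^2\delta^{2/3}\sigma^{2N/3-2}\le1$. Hence
\begin{align*}
 \mathcal L\Psi\ge5N\sigma^{N-2}+\left(\frac{\eps^4}{v^2}-\frac{5L}{v}\right)\Psi\ge5N\sigma^{N-2}-\frac{7L^2}{\eps^4}\Psi>0 .
\end{align*}

By (\ref{eq:init}) and Claim~\ref{cl:2}, there is $C_1$ such that $|q|<C_1\delta\Psi$ at $t=0$ and on $r=\theta\sqrt\sigma$. This also holds at $v=0$, where $q=0$. Suppose $C_1\delta\Psi\pm q$ had a first zero. It would be an interior point, and there $\mathcal L(C_1\delta\Psi\pm q)\le0$. This contradicts $\mathcal L\Psi>0$ and proves Claim~\ref{cl:3}.

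Claims~\ref{cl:2} and~\ref{cl:3} give $|q|\le C_2\delta\min\{\rho,1\}^{2N-2}$ everywhere. Take $K\ge2C_2$, large enough that $t=0$ is admissible by (\ref{eq:init}), and then take $\delta_0$ small. The bounds for $\eps$ follow from Claim~\ref{cl:1}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $K$ as in Proposition~\ref{prop:improve}, and let $\delta$ be small. We first find $\lambda$ for which every $t_1<1$ is admissible.

If $|\mu(0)|\ge1$, set $t_*(\lambda)=0$. Otherwise let $t_*(\lambda)$ be the supremum of the admissible times $t_1$ such that $|\mu|<1$ on $[0,t_1]$. Suppose that $t_*(\lambda)<1$ for all $|\lambda|\le2$.

By Lemma~\ref{lem:exist}, the solution extends past $t_*$. The time $t_*$ is admissible, and $|\mu(t_*)|\le3$. By Proposition~\ref{prop:improve}, the inequalities (\ref{eq:boot}) hold on $[0,t_*]$ with room to spare. Since $q$ decays uniformly at infinity, they persist for slightly later times and for nearby $\lambda$. It follows that $|\mu(t_*)|\ge1$.

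By (\ref{eq:mu}), $|\mu|$ has positive derivative at admissible times when $|\mu|\ge\frac12$. Therefore $t_*$ depends continuously on $\lambda$. So
\begin{align*}
 \lambda\longmapsto\mu(t_*)/|\mu(t_*)|
\end{align*}
is a continuous map from the ball $\{|\lambda|\le2\}$ to $S^{N-1}$. On the boundary we have $t_*=0$, and by (\ref{eq:mu0}) the map has degree one there. This is impossible. Hence some $\lambda$ gives a solution satisfying (\ref{eq:boot}) on $[0,1)$. In particular,
\begin{align}
 \eps(t)\asymp\delta^{\frac13}(1-t)^{\frac N3}. \label{eq:eps}
\end{align}

The field $V$ of Lemma~\ref{lem:reduce} has bounded $\partial_v$-component, so its flow exists on $[0,1)$. Let $\varphi(t)$ be the pull-back of $\varphi_{P(t)}$ by this flow. It solves the Laplacian flow. Since $P$ is bounded, $z=O(r^{-4})$, and each time slice is complete and asymptotically conical. We check the remaining properties on $\varphi_P$.

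Put $\ell=\eps+r$. By (\ref{eq:Pclose}), the pair $(\ell^{-4}P,\ell^{-3}v)$ stays in a fixed compact subset of $\mathcal D$. Hence $Y\asymp\ell^2$. By Lemma~\ref{lem:reduce}, (\ref{eq:boot}) and (\ref{eq:eps}),
\begin{align*}
 |\tau|\le\frac{CL}{(\eps+r)^2}\le C\delta^{\frac13}(1-t)^{\frac N3-1}+C\delta\min\{r,1\}^{2N-4}.
\end{align*}
This is at most $\eta$ when $\delta$ is small.

Next fix $(r,t)$, and consider the points $(r',t')$ with $|r'-r|\le\ell/2$ and $\max\{0,t-\ell^2\}\le t'\le t$. By (\ref{eq:eps}), $\eps(t')+r'\asymp\ell$ at all these points. After rescaling by $\ell$, equation (\ref{eq:Pxi}) is uniformly parabolic there, and $P$ is bounded. If this region reaches $t'=0$, the rescaled $P_0$ is bounded in every $C^k$. The estimates used in Lemma~\ref{lem:exist} then bound all derivatives of the rescaled $P$. Thus
\begin{align}
 |\nabla^kRm|+|\nabla^{k+1}\tau|\le C_k(\eps+r)^{-2-k}. \label{eq:curv}
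\end{align}
So the flow is regular, and the upper bound in (\ref{eq:rate}) holds.

The zero section is the fixed set of the isometry which acts as $-1$ on the fibres, so it is totally geodesic. Its metric is $\eps^2g_2$. Therefore $\sup_M|Rm|\ge C^{-1}\eps^{-2}$, which completes (\ref{eq:rate}).

Finally, fix $A>0$. On $\{r\le A\eps\}$ we have $|\eps^{-4}P-1|\le A^3L/\eps$, and this tends to $0$ as $t\to1$. Together with the derivative bounds above, this shows that the rescaled function converges smoothly to $P\equiv1$. That is the Bryant--Salamon structure.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:exp}]
Since $R=-\frac12|\tau|^2$, Theorem~\ref{thm:ratio} gives $p\ge2$. The flows in Theorem~\ref{thm:main} have $p=2N/3$ for every integer $N\ge3$.
\end{proof}

\begin{remark}
For $N\ge4$, the torsion estimate above shows that $|\tau|\to0$ as $(r,t)\to(0,1)$. So the curvature can blow up even where the scalar curvature tends to zero.
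\end{remark}

To carry this singularity to a closed manifold, one would need a closed $G_2$-structure containing a large piece of the Bryant--Salamon manifold. One would also need a substitute for Propositions~\ref{prop:neck} and~\ref{prop:improve} without symmetry. We leave both questions open.

\end{document}
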